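# Exact ground-state energy and backbone of the two-dimensional Edwards-Anderson ±J spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground states of the square-lattice ±J spin glass have been studied mainly by numerical means. We prove an identity that expresses several of their disorder averages through critical bond percolation, at every finite size. For rectangles with sides along the lattice diagonals, the domain-wall energy is distributed as a sum of random signs, one for each percolation interface crossing the sample. Hence the stiffness exponent is exactly zero. The rigid lattice crosses a nearly square sample with probability between $1/4$ and $1-1/\sqrt2$ at all sizes, so its crossing behavior is critical. Combined with the exact solution of the Potts model, the identity gives the ground-state energy per spin, $(3\sqrt3-8)/2=-1.401924\ldots$, and the fraction of rigid bonds, $(51-27\sqrt3)/8=0.529329\ldots$

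## I. INTRODUCTION

The Edwards-Anderson model with bimodal couplings [1] has a highly degenerate ground state (GS). Some bonds are nevertheless satisfied in every GS, or frustrated in every GS. They form the *rigid lattice* (RL) [2], and the others form the *flexible lattice* (FL). Two spins are *solidary* if their relative orientation is the same in every GS.

Romá, Risau-Gusman, Ramirez-Pastor, Nieto and Vogel [3] studied these structures numerically. In two dimensions they measured a rigid fraction $h=0.531(2)$ and found only about 5% of the rigid bonds frustrated. Their crossing probabilities showed no clear trend with size. They judged non-percolation most likely, while noting that $h$ was close to an apparent threshold and that the exponents resembled those of random percolation.

Other simulations suggest marginal behavior. The domain-wall energy saturates with size [4], and the backbone appears to be fractal [5,6]. Thomas, Huse and Middleton [6] reported that it percolates in a fraction of samples strictly between zero and one. The GS energy per spin has been estimated as $-1.40193(2)$ [7]. Exact energies are known for narrow strips [8], and percolation clusters govern the first level of a recent hierarchical description of the GS [9]. To our knowledge, the energy, the rigid fraction and the domain-wall distribution have not been obtained exactly in two dimensions.

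Here we obtain all three, together with the crossing probability of the RL. The reduction to percolation is proved in full, and the bounds on crossing use only standard percolation theorems. The closed forms of two percolation constants rely in addition on Baxter's solution of the Potts model.

Section II introduces the model and proves the basic identity. Section III applies it to solidary spins, to the size and percolation of the backbone, and to the energy. Section IV discusses the scope of the results, and Sec. V concludes.

## II. MODEL AND METHOD

We consider

$$H=-\sum_{(i,j)}J_{ij}\sigma_i\sigma_j,\qquad \sigma_i=\pm1,\quad J_{ij}=\pm1, \tag{1}$$

on a finite graph $G$ drawn in the plane. Parallel bonds are allowed, but no bond joins a site to itself. Unless stated otherwise, the couplings are independent fair signs, and $[\,\cdot\,]$ is the average over them. Let $f(G)$ be the number of frustrated bonds in a GS. With $N_B$ bonds, the GS energy is $U=-N_B+2f$.

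Take a site $o$ of degree four, with bonds $1,2,3,4$ in cyclic order. To *split* $o$ is to replace it by two sites of degree two, each with its own spin. There are two planar ways to do this. The grouping $\{1,2\},\{3,4\}$ gives a graph $G'$, and the grouping $\{1,4\},\{2,3\}$ gives $G''$. The couplings are unchanged.

Suppose that all degrees in $G$ are even. We claim that for every choice of couplings

$$f(G)=\max\{f(G'),f(G'')\}, \tag{2}$$

and that

$$[f(G)]_o=\tfrac12[f(G')]_o+\tfrac12[f(G'')]_o+\tfrac14 . \tag{3}$$

Here $[\,\cdot\,]_o$ averages over the four couplings at $o$ only, with all others fixed arbitrarily. Equation (2) is a local form of Seymour's theorem on packing frustrated cycles [10]. Equation (3) is the new ingredient. The proof has four steps.

1. *Terminals.* Let $g(s)$ be the value of $f(G)$ when the couplings at $o$ are $s=(s_1,s_2,s_3,s_4)$. Equivalently, make these four bonds ferromagnetic, detach them from $o$, and end them on four terminal spins frozen to the values $s_i$. Then $g(s)$ is the least number of frustrated bonds. Since $g(-s)=g(s)$, we identify $s$ with $-s$, leaving eight patterns. Put $As=(s_1,s_2,-s_3,-s_4)$ and $Bs=(s_1,-s_2,-s_3,s_4)$. Minimizing over the relative orientation of the two new spins gives
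$$f(G')=\min\{g(s),g(As)\},\qquad f(G'')=\min\{g(s),g(Bs)\}. \tag{4}$$

2. *Parity.* Because degrees are even, reversing a spin changes the number of frustrated bonds by an even amount. Thus $f$ has the parity of the number of negative couplings, and reversing one coupling changes $f$ by exactly $\pm1$. The sign of $s_1s_2s_3s_4$ divides the patterns into two classes of the form $\{s,As,Bs,ABs\}$. Each pattern is one reversal away from every pattern in the other class. Let $m=\min g$, and let $\mathcal M$ be the set of minimizing patterns. Then $\mathcal M$ lies in one class, where $g$ equals $m$ or $m+2$. On the other class $g=m+1$.

3. *Planarity.* The set $\mathcal M$ cannot contain both $s$ and $ABs=(s_1,-s_2,s_3,-s_4)$. Suppose it did, and let $\sigma,\tau$ be optimal configurations for these terminal values. The overlap $q=\sigma\tau$ is $+1$ at terminals 1 and 3, and $-1$ at terminals 2 and 4. In the plane, a path from 1 to 3 must meet any path from 2 to 4. Hence some connected cluster of constant $q$ contains exactly one terminal. Reverse both $\sigma$ and $\tau$ on this cluster, as in Houdayer's move [11]. Each bond leaving the cluster is frustrated in exactly one of the two configurations, both before and after the move. The total number of frustrated bonds therefore remains $2m$. But both terminal patterns now lie in the other class, so this total is at least $2m+2$, a contradiction.

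4. *Counting.* Regard the class containing $\mathcal M$ as a square whose sides are the moves $A$ and $B$. By step 3, $\mathcal M$ is one corner or two adjacent corners. By Eq. (4), $f(G)-f(G')$ is 2 if $s\notin\mathcal M$ and $As\in\mathcal M$, and is zero otherwise. The same holds for $G''$ with $B$. Since $As$ and $Bs$ cannot both lie in $\mathcal M$, Eq. (2) follows. Exactly two sides of the square leave $\mathcal M$. Hence $2f(G)-f(G')-f(G'')$ sums to 4 over the eight patterns, which is Eq. (3).

Splitting preserves planarity and even degrees, so it can be repeated. Let $W$ be a set of degree-four sites whose bonds carry independent fair signs. The remaining couplings may be fixed. Let $\omega$ assign an independent, equally likely splitting to each site of $W$, giving a graph $G^\omega$, and let $\langle\,\cdot\,\rangle$ average over $\omega$. Then

$$[f(G)]=\tfrac14|W|+\big\langle[f(G^\omega)]\big\rangle . \tag{5}$$

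Our square-lattice sample $\Lambda$ has spins at the integer points $(i,j)$ of $[0,2M]\times[0,2L]$ with $i+j$ odd. Bonds join points that differ by $(\pm1,\pm1)$. This is a rectangle with free sides cut along the lattice diagonals. It has $4ML$ bonds and $N=2ML+M+L$ spins. Boundary sites have degree two, and the other $2ML-M-L$ sites have degree four.

The points with both coordinates odd form a square grid $\mathcal P$ with $M$ columns and $L$ rows. The degree-four sites of $\Lambda$ are the midpoints of its edges. Call an edge of $\mathcal P$ *open* if the splitting at its midpoint runs along the edge, and *closed* if it cuts across it. Then $\omega$ is bond percolation on $\mathcal P$ at the critical value $p=1/2$. The loops of $\Lambda^\omega$ are the boundaries of its clusters [12]. We write $\mathbb P$ for percolation probabilities.

## III. EXACT RESULTS

### A. Solidary spins

Let $x$ and $y$ be distinct sites on a common face of $G$. They may have any degrees, while all other sites have degree two or four. Let $f_\pm$ be the least number of frustrated bonds when $\sigma_x\sigma_y=\pm1$, and set $\Delta=f_--f_+$. The domain-wall energy between $x$ and $y$ is $2\Delta$, and the two spins are solidary exactly when $\Delta\neq0$.

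Split all degree-four sites other than $x$ and $y$. The graph falls into closed loops and chains ending at $x$ or $y$. Let $n(\omega)$ count the chains from $x$ to $y$. We show that

$$\Delta\ \text{ has the same distribution as }\ \varepsilon_1+\dots+\varepsilon_{n(\omega)}, \tag{6}$$

where the $\varepsilon_i$ are fair signs, independent of each other and of $\omega$.

The sites $x$ and $y$ are the only ones that can have odd degree, so their degrees have equal parity. Reversing $\sigma_x$ shows that $\Delta$ has this parity too. For any $t\ge0$ of the same parity, draw $t$ antiferromagnetic bonds from $x$ to $y$ through their common face. The resulting graph $G_t$ is planar, has even degrees, and satisfies

$$f(G_t)=\min\{f_++t,\;f_-\}=f_--(\Delta-t)_+ , \tag{7}$$

where $(r)_+=\max\{r,0\}$. The same holds for $G^\omega$, with its own value $\Delta^\omega$.

Apply Eq. (5) to $G_t$, and subtract the same equation for a value of $t$ larger than $N_B$. This gives

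$$[(\Delta-t)_+]=\big\langle[(\Delta^\omega-t)_+]\big\rangle .$$

The difference between the equations for $t$ and $t+2$ shows that $\Delta\ge t+2$ and $\Delta^\omega\ge t+2$ have equal probabilities. Both variables are symmetric, as one sees by reversing all couplings at $x$. Their distributions therefore coincide. Finally, each chain from $x$ to $y$ contributes the product of its couplings to $\Delta^\omega$, while the other chains and loops contribute nothing. This proves Eq. (6).

In the same setting we also have, sample by sample,

$$\Delta\ne0\iff x\text{ and }y\text{ are joined by a path in the RL}. \tag{8}$$

A rigid path fixes $\sigma_x\sigma_y$, which gives one direction. For the other, a gauge transformation at $x$ lets us assume $\Delta>0$. Take $t=\Delta$. By Eq. (7), every GS of $G$ is a GS of $G_t$.

Repeated use of Eq. (2) gives a splitting $\omega$ with $f(G_t^\omega)=f(G_t)$. Every GS of $G$, copied onto the split sites, is then a GS of $G_t^\omega$ with $\sigma_x\sigma_y=1$. This forces $\Delta^\omega\ge t>0$, so some chain from $x$ to $y$ has a positive product of couplings. In any GS of $G_t^\omega$ with $\sigma_x\sigma_y=1$, that chain is entirely satisfied. Its bonds are thus satisfied in every GS of $G$, which proves Eq. (8).

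In particular, the solidary spins without a rigid connection found in Ref. [3] cannot occur for such pairs on a common face.

### B. Size of the backbone

Consider a bond of $\Lambda$ with coupling $J$, whose ends $x,y$ have degree four. Delete it and apply Sec. III A. The ends now have degree three, so $\Delta\in\{\pm1,\pm3\}$, independently of $J$.

With the bond restored, the best configuration that frustrates it has $J\Delta+1$ more frustrated bonds than the best one that satisfies it. The bond is therefore rigid and satisfied if $J\Delta>0$, flexible if $J\Delta=-1$, and rigid and frustrated if $J\Delta=-3$. By Eq. (6),

$$\Pr(\text{rigid, satisfied})=\tfrac12,\qquad \Pr(\text{rigid, frustrated})=\tfrac18\,\mathbb P(n=3). \tag{9}$$

The sites $x,y$ are the midpoints of two perpendicular edges $zz_1$ and $zz_2$ of $\mathcal P$. Remove these edges. The five planar pairings of the six remaining bonds at $x$ and $y$ correspond to the five ways of dividing $z,z_1,z_2$ among clusters. We have $n=3$ exactly when $z_1$ and $z_2$ are connected to each other but not to $z$.

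Let $c$ be the probability of this event on the infinite lattice. Critical clusters are finite [13], so $\mathbb P(n=3)\to c$ as the distance to the boundary grows. The mean fraction of rigid bonds therefore converges, as $M,L\to\infty$, to

$$h=\tfrac12+\tfrac c8 . \tag{10}$$

There is an elementary bound on $c$. Each of $z_1,z_2$ needs one of its three remaining edges open. Also, each of two disjoint three-edge detours, from $z$ to $z_1$ and from $z$ to $z_2$, must contain a closed edge. The Harris inequality [13] gives $c\le(7/8)^4$, so $1/2<h<0.574$.

To evaluate $c$ we use two published results on the critical Potts model.

The first is its free energy [14]. Give the two splittings the weights $\sin(\mu/2\pm\phi)/\sin\mu$, and give each loop the weight $2\cos\mu$. The partition function per split site, $\lambda$, is then

$$\ln\lambda=\int_{-\infty}^{\infty}\frac{\cosh[(\pi-2\mu)t]\,(\cosh\mu t-\cosh2\phi t)}{2t\sinh\pi t\,\cosh\mu t}\,dt . \tag{11}$$

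At $\mu=\pi/3$ this is anisotropic percolation with edge probabilities $p$ and $1-p$, where $p=\frac12-\frac{\sqrt3}{2}\tan\phi$.

Divide $\lambda$ by the sum of the two weights. The logarithm of that sum is Eq. (11) with the ratio $\cosh[(\pi-2\mu)t]/\cosh\mu t$ replaced by one. Differentiating with respect to the loop weight at $\mu=\pi/3$ gives the number of loops per edge,

$$\ell=\frac{\sqrt3}{2}\int_{-\infty}^{\infty}\frac{\tanh(\pi t/3)\,[\cosh(\pi t/3)-\cosh2\phi t]}{\sinh\pi t}\,dt=\frac12-\frac{3}{2\cos\phi\,(2\cos\phi+\sqrt3)} . \tag{12}$$

The integral reduces to tabulated ones through $\sinh3r=\sinh r\,(4\cosh^2r-1)$.

Let $\Pi(p)$ be the probability that the ends of an edge of probability $p$ are connected without using it. Opening the edge adds one loop in that case and removes one otherwise. Duality gives $\Pi(1-p)=1-\Pi(p)$. Thus $d\ell/dp=2\Pi(p)-1$, and

$$\Pi(p)=\frac12+\frac{\sqrt3\,\sin\phi\,(4\cos\phi+\sqrt3)}{2\,(2\cos\phi+\sqrt3)^2},\qquad \Pi(0)=\frac{11}{16},\qquad -\Pi'(\tfrac12)=16-9\sqrt3 . \tag{13}$$

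The second result is $Z$-invariance [15]. A single-edge average in these models depends only on the two rapidity lines crossing at that edge. Hence Eq. (13) also holds on the critical anisotropic triangular lattice.

As checks, at $p=2\sin(\pi/18)$ Eq. (13) gives $p+(1-p)\Pi=0.714274$, the known nearest-neighbor connectivity of the triangular lattice [16]. The value $11/16$ is the diagonal connectivity of the square lattice, measured as $0.6875000(2)$ [16].

Now take the triangular lattice with probabilities $p,p,p_0$, where criticality requires $p_0=(1-2p)/(1-p^2)$. Remove a triangle $zz_1z_2$ whose side $z_1z_2$ has probability $p_0$. In the remaining lattice, define the following probabilities:

- $a$: all three vertices are connected;
- $b$: only $z$ and $z_1$ are connected, or equally, only $z$ and $z_2$;
- $c$: only $z_1$ and $z_2$ are connected.

Duality and the star-triangle relation show that the probability of no connection is also $a$. Restoring two sides of the triangle at a time gives

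$$2a+2b+c=1,\qquad \Pi(p_0)=a(1+p^2)+2pb+c,$$

$$\Pi(p)-\tfrac12=p_0(pa+b)-(\tfrac12-p)\,c .$$

As $p\to1/2$ we have $p_0\to0$ and recover the square lattice with two edges removed. The probabilities converge because the limiting clusters are finite. Dividing the last equation by $\frac12-p$ before taking the limit, we obtain

$$\tfrac54a+b+c=\tfrac{11}{16},\qquad \tfrac43a+\tfrac83b-c=16-9\sqrt3 .$$

Together with the normalization, these give $a=\frac34-2c$ and $c=47-27\sqrt3$. Therefore

$$\boxed{h=\frac{51-27\sqrt3}{8}=0.529329\ldots} \tag{14}$$

### C. Percolation of the backbone

Merge the $L$ sites on the left side of $\Lambda$ into a single spin $x$, and those on the right side into a spin $y$. The top and bottom remain free. Let $Q$ be the probability that the RL joins $x$ to $y$.

Let $K$ be the number of clusters of $\mathcal P$ that join its first column to its last. The outer boundary of such a cluster meets the sides of the rectangle in their cyclic order, so it supplies exactly two chains from $x$ to $y$. No other loop supplies any. Thus $n=2K$, and Eqs. (6) and (8) give

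$$\boxed{Q=1-\Big\langle\binom{2K}{K}4^{-K}\Big\rangle} \tag{15}$$

for all $M$ and $L$. In particular,

$$\tfrac12\,\mathbb P(K\ge1)\le Q\le\mathbb P(K\ge1).$$

By the Russo-Seymour-Welsh theorem [13], $Q$ stays bounded away from both 0 and 1 at every fixed aspect ratio. The limit of $\mathbb P(K\ge1)$ is given by Cardy's formula, for which a proof on this lattice appears in a recent preprint [17].

For $M=L+1$ the bounds become explicit. Self-duality gives $\mathbb P(K\ge1)=1/2$, and the van den Berg-Kesten inequality gives $\mathbb P(K\ge j)\le2^{-j}$ [13]. With $w_j=\binom{2j}{j}4^{-j}$, Eq. (15) reads

$$Q=\sum_{j\ge1}(w_{j-1}-w_j)\,\mathbb P(K\ge j).$$

The first term is $1/4$, and all terms are nonnegative. Using $\sum_{j\ge0}w_j2^{-j}=\sqrt2$, we find

$$\frac14\le Q\le1-\frac1{\sqrt2}=0.2928\ldots\qquad\text{for every }L. \tag{16}$$

The criterion for percolation adopted in Ref. [3], $Q\to1$, therefore fails. So does the behavior $Q\to0$ expected below a threshold.

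In the same geometry, Eq. (6) gives the mean square domain-wall energy as

$$[(2\Delta)^2]=8\langle K\rangle\in[4,8]. \tag{17}$$

The stiffness exponent is thus exactly zero, as was inferred numerically in Ref. [4].

We can also leave all four sides free and take any two boundary spins $x,y$. Then $n=2$ if their adjacent vertices $\bar x,\bar y$ of $\mathcal P$ share a cluster, and $n=0$ otherwise. Hence

$$\Pr(x\text{ and }y\text{ are joined in the RL})=\tfrac12\,\mathbb P(\bar x\leftrightarrow\bar y). \tag{18}$$

Along the boundary, the connectivity of the RL is exactly half that of critical percolation, and it vanishes at large distance.

### D. Average energy

Split every degree-four site of the free sample $\Lambda$. Each resulting loop contains one frustrated bond with probability $1/2$, and none otherwise.

If $\omega$ has $k$ clusters and $N_{\rm op}$ open edges, Euler's relation gives $2k+N_{\rm op}-ML$ loops. Since $\langle N_{\rm op}\rangle=(2ML-M-L)/2$, Eq. (5) yields

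$$[U]=2\langle k\rangle-3ML-M-L . \tag{19}$$

The case $M=L=2$ can be checked by hand. The sample consists of five plaquettes forming a cross. If the central plaquette is unfrustrated, $f$ is the number of frustrated arms. If it is frustrated, the same holds unless no arm is frustrated, in which case $f=2$. Thus $[f]=33/16$ and $[U]=-95/8$. Percolation on a four-cycle has $\langle k\rangle=33/16$, and Eq. (19) also gives $-95/8$.

Let $\kappa$ be the number of clusters per site in critical bond percolation. Equation (19) proves that the GS energy per spin tends to $\kappa-3/2$. The Temperley-Lieb value [18] is $\kappa=(3\sqrt3-5)/2$, which is also Eq. (12) at $\phi=0$. Therefore

$$\boxed{\lim\frac{[U]}{N}=\frac{3\sqrt3-8}{2}=-1.4019238\ldots} \tag{20}$$

Changing or deleting one bond changes $U$ by at most two. The limit is thus self-averaging, and cutting a large sample into blocks shows that it also holds for ordinary squares with free or periodic boundaries.

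Let $u=\kappa/2-3/4$ be the limiting energy per bond. Define $u_{\rm RL}$ and $u_{\rm FL}$ as the mean energy of each sublattice divided by its mean number of bonds. By Eq. (9), the rigid satisfied and rigid frustrated bonds have densities $1/2$ and $h-1/2$. Consequently,

$$u_{\rm RL}=-\frac{1-h}{h}=-0.8892\ldots,\qquad u_{\rm FL}=1+\frac{u}{1-h}=-0.4893\ldots \tag{21}$$

The frustrated fractions are $5.54\%$ in the RL and $25.5\%$ in the FL.

The ordering $u_{\rm RL}<u<u_{\rm FL}$ observed in Ref. [3] does not depend on the Potts solution. It is equivalent to $h<4/(7-2\kappa)$. Isolated vertices alone give $\kappa\ge1/16$, so the right side exceeds $0.58$, whereas $h<0.574$.

## IV. DISCUSSION

The exact values agree with the published numerical estimates.

| Quantity | This work | Numerical estimate |
|---|---|---|
| GS energy per spin | $-1.401924$ | $-1.40193(2)$ [7] |
| Fraction of rigid bonds | $0.529329$ | $0.531(2)$ [3] |
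| Frustrated fraction of the RL | $5.54\%$ | about $5\%$ [3] |
| Stiffness exponent | $0$ | $0$ [4] |

Equation (16) also accounts for the difficulty met in Ref. [3]. If the crossing probability stays away from both 0 and 1, no increase in size will separate $h$ from the apparent threshold. No tuning is involved: the two splittings enter Eq. (3) with equal weights, and $p=1/2$ is critical on the square lattice. The reduction recalls the exact relation between the spin quantum Hall transition and percolation [19], although the mechanism here is combinatorial.

The results have the following limits.

- The proof needs planarity and even degrees. Tori are not planar, and free sides parallel to the lattice axes have sites of degree three. The crossing, domain-wall and rigidity results are therefore established for the samples described above, not for the boundary conditions of Ref. [3]. Equation (20) is free of this restriction.
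- The correspondence concerns averages and distributions. It does not identify individual rigid clusters with percolation clusters.
- Equation (6) requires two sites on a common face. We have not determined the bulk fractal dimension of the backbone, nor proved the absence of an infinite rigid cluster in the bulk.
- The three-dimensional problem remains open.

## V. CONCLUSIONS

On a planar graph with even degrees, splitting a degree-four site at random lowers the mean number of frustrated bonds by exactly $1/4$. For the square-lattice ±J model, this identity reduces the GS energy, the size of the rigid lattice and the domain-wall distribution to critical bond percolation. It gives closed forms for the first two and shows that the stiffness exponent vanishes. It also shows that the rigid lattice crosses large samples with a probability that tends neither to zero nor to one.

## References

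[1] S. F. Edwards and P. W. Anderson, J. Phys. F **5**, 965 (1975).

[2] F. Barahona, R. Maynard, R. Rammal, and J. P. Uhry, J. Phys. A **15**, 673 (1982).

[3] F. Romá, S. Risau-Gusman, A. J. Ramirez-Pastor, F. Nieto, and E. E. Vogel, Phys. Rev. B **82**, 214401 (2010); arXiv:1008.1249.

[4] A. K. Hartmann and A. P. Young, Phys. Rev. B **64**, 180404 (2001).

[5] A. K. Hartmann, Phys. Rev. B **77**, 144418 (2008).

[6] C. K. Thomas, D. A. Huse, and A. A. Middleton, Phys. Rev. Lett. **107**, 047203 (2011).

[7] R. G. Palmer and J. Adler, Int. J. Mod. Phys. C **10**, 667 (1999).

[8] T. Kadowaki, Y. Nonomura, and H. Nishimori, arXiv:cond-mat/9601033.

[9] *Exact Ground States of Two Dimensional ±J Spin Glasses*, arXiv:2504.06953.

[10] P. D. Seymour, Proc. London Math. Soc. **42**, 178 (1981).

[11] J. Houdayer, Eur. Phys. J. B **22**, 479 (2001).

[12] R. J. Baxter, S. B. Kelland, and F. Y. Wu, J. Phys. A **9**, 397 (1976).

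[13] G. Grimmett, *Percolation*, 2nd ed. (Springer, 1999), Chaps. 2 and 11.

[14] R. J. Baxter, *Exactly Solved Models in Statistical Mechanics* (Academic Press, 1982), Chaps. 8 and 12.

[15] R. J. Baxter, Philos. Trans. R. Soc. London A **289**, 315 (1978).

[16] H. Hu, H. W. J. Blöte, R. M. Ziff, and Y. Deng, Phys. Rev. E **90**, 042106 (2014).

[17] OpenAI, *Conformal Limits of Critical Square-Lattice Random-Cluster Interfaces*, preprint (2026), github.com/openai/math.

[18] H. N. V. Temperley and E. H. Lieb, Proc. R. Soc. London A **322**, 251 (1971); R. M. Ziff, S. R. Finch, and V. S. Adamchik, Phys. Rev. Lett. **79**, 3447 (1997).

[19] I. A. Gruzberg, A. W. W. Ludwig, and N. Read, Phys. Rev. Lett. **82**, 4524 (1999).
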